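# An elementary proof that the self-dual FK Wulff crystal becomes round as q ↓ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Manolescu and Mohanarangan proved that the correlation length of self-dual FK percolation becomes isotropic as $q\downarrow4$. Their proof builds on rotational invariance at $q=4$. We give a short proof that uses nothing about $q=4$. Its inputs are the textbook properties of FK percolation, the commutation of six-vertex transfer matrices, and elementary complex analysis. The proof also gives a rate of convergence and the exact Wulff shape for every $q>4$.

## 1. Results

Let $q>4$ and write $\sqrt q=2\cosh\lambda$ with $\lambda>0$. Let $\phi$ be the free infinite-volume FK measure on the square lattice at $p_c=\sqrt q/(1+\sqrt q)$. With $e_\theta=(\cos\theta,\sin\theta)$, set
$$
\xi_q(\theta)^{-1}=\lim_{n}-\tfrac1n\log\phi\big[0\leftrightarrow\lfloor ne_\theta\rfloor\big],\qquad
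\zeta_q(\theta)^{-1}=\lim_{n}-\tfrac1n\log\phi\big[0\leftrightarrow\{z:\langle z,e_\theta\rangle\ge n\}\big].
$$

**Theorem 1.** For $4<q\le10^6$ and all $\theta_1,\theta_2$,
$$
\Big|\frac{\xi_q(\theta_1)}{\xi_q(\theta_2)}-1\Big|\le e^{-\pi^2/\lambda},\qquad
\Big|\frac{\zeta_q(\theta_1)}{\zeta_q(\theta_2)}-1\Big|\le e^{-\pi^2/\lambda}.
$$

Since $\lambda\to0$ as $q\downarrow4$, this contains the main theorem of Manolescu and Mohanarangan [MM, Theorem 1.1].

The statement is unaffected by rotating and scaling the lattice. From now on the square lattice is $\mathbb L=\{z\in\mathbb Z^2:z_1+z_2\text{ even}\}$, with edges in the directions $(\pm1,\pm1)$. By FKG and subadditivity, $\tau(z)=\lim_n-\frac1n\log\phi[0\leftrightarrow nz]$ extends to a seminorm on $\mathbb R^2$ with the symmetries of the square, and
$$\phi[0\leftrightarrow z]\le e^{-\tau(z)}.\tag{1}$$
The Wulff shape is the compact convex set
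$$W=\{t:\langle t,z\rangle\le\tau(z)\text{ for all }z\},$$
and $\tau$ is its support function. For real $v$ put
$$
g(v)=\sum_{l=1,3,5,\dots}\gamma_l\cos\frac{l\pi v}{2\lambda},\qquad \gamma_l=\frac{4}{l\sinh(l\pi^2/2\lambda)} .
$$

**Theorem 2.** For every $q>4$, $\tau$ is a norm, and the part of $\partial W$ in the first quadrant is the curve $(g(\lambda-v),g(v))$, $0\le v\le\lambda$.

*Proof of Theorem 1 from Theorem 2.* Let $\delta=e^{-\pi^2/\lambda}$, which is at most $1/4$ for $q\le10^6$. With suitable signs,
$$g(v)+ig(\lambda-v)=\sum_l\gamma_le^{\pm il\pi v/2\lambda}.$$
So $\partial W$ lies between the circles of radii $r_\pm=\gamma_1\pm\sum_{l\ge3}\gamma_l$, and $r_-|z|\le\tau(z)\le r_+|z|$. Hence $\xi_q(\theta)^{-1}\in[r_-,r_+]$. The same holds for $\zeta_q(\theta)^{-1}$: bound the probability below by using one target vertex, and above by summing (1) over $|z|\ge n$. Finally, $\gamma_l/\gamma_1\le\delta^{(l-1)/2}/3$ for $l\ge3$, so $r_+/r_-\le(3-2\delta)/(3-4\delta)\le1+\delta$. ∎

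### Previous work and what is new

The only earlier proof of isotropy that we know is that of [MM], and it gives no rate. It follows the extremal point of a cluster through track exchanges on isoradial half-planes. It needs:

- the vanishing-drift theorem from the proof of rotational invariance [DKKMO];
- crossing estimates and exponential decay on isoradial graphs [DLM];
- arm separation, arm exponents and incipient infinite clusters.

In the single diagonal direction, the value $\tau(0,1)=g(0)$ was computed by Bethe ansatz in [DGHMT]. The full crystal shape was derived non-rigorously by Fujimoto [F]; see also [Ru].

We use none of these results. What is new is the proof, the rate in Theorem 1 and, as far as we know, a rigorous determination of $W$. We neither need nor reprove the auxiliary isoradial universality theorem of [MM].

The idea is as follows. The set $W$ can be read off from a Perron–Frobenius eigenvalue, which is the value at $1$ of a polynomial. We locate the few zeros of this polynomial in an annulus. The Poisson–Jensen formula then expresses the eigenvalue through the Green function of the annulus, which is $g/2$.

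Several ingredients are classical ideas, reproved here in the form we need:

- orienting loops [BKW];
- comparing many crossing clusters with the two-point function [DGHMT];
- Baxter's $TQ$ equation [B], fusion [KRS] and the inversion relation [S];
- applying the argument principle to an auxiliary function [KBP, DV];
- continuation from $q=\infty$ [YY, DGHMT].

### Facts used without proof

The first three are standard for $q\ge1$; see [G, Chapters 3, 4, 6]. Write $\phi^0_H$ for the free measure on a finite graph $H$, and $\phi^1$ for the wired measure on $\mathbb L$.

- **(P1)** FK measures satisfy FKG and finite energy. The measures $\phi$ and $\phi^1$ have the lattice symmetries, $\phi^1$ dominates $\phi$, and $\phi^0_H$ increases to $\phi$ as $H\uparrow\mathbb L$.
- **(P2)** Given the edges outside a subgraph $H$, the configuration in $H$ dominates $\phi_H^0$. Under a free measure on a finite graph, given the clusters of a set of vertices, the configuration on the remaining vertices has the free law.
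- **(P3)** At $p_c$, the dual of an FK measure on a planar graph is an FK measure with the same parameters. The dual of $\phi$ is $\phi^1$.
- **(YB)** Periodic six-vertex transfer matrices with positive weights $(a,b,c)$ commute if they have the same value of $(a^2+b^2-c^2)/ab$ and the same diagonal twist, that is, the same horizontal field. See [B, Chapter 9] and [RS, §1.2].

## 2. Reduction to two propositions

Put $s=e^{-\lambda}$ and $\Omega=\{x\in\mathbb C:s<|x|<1/s\}$. Define
$$
G(v)=\sum_{j\in2\mathbb Z+1}\log\Big|\cot\frac{\pi(v+i\pi j)}{4\lambda}\Big| .
$$
This function is $2\pi i$-periodic and vanishes on the lines $\operatorname{Re}v=\pm\lambda$. Between them it is harmonic, apart from logarithmic poles at the odd multiples of $i\pi$. So $G(v)$ is the Green function of $\Omega$ with pole at $1$, evaluated at $x=-e^v$.

For $\pm\operatorname{Im}w>0$ we have $\log|\cot(w/2)|=2\operatorname{Re}\sum_{l\text{ odd}}e^{\pm ilw}/l$. Summing over $j$ gives $2G(v)=g(v)$ for real $v$. In particular $g>0$ on $[0,\lambda)$ and $g(\lambda)=0$.

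**The transfer matrix.** Let $N$ be a large multiple of $4$, let $k\ge0$ be even, and let $h\ge0$. Put
$$
n=\tfrac N2-k,\qquad \mu=e^{hN/2},\qquad a=1-sx,\qquad b=x-s,\qquad c=\frac{1-s^2}{\sqrt s}.
$$
Note that $n$ is even. Let $D=\operatorname{diag}(\mu,\mu^{-1})$ and
$$
L_{++}=\begin{pmatrix}a&0\\0&b\end{pmatrix},\quad
L_{--}=\begin{pmatrix}b&0\\0&a\end{pmatrix},\quad
L_{+-}=\begin{pmatrix}0&0\\cx&0\end{pmatrix},\quad
L_{-+}=\begin{pmatrix}0&c\\0&0\end{pmatrix}.
$$
For $\sigma,\sigma'\in\{\pm\}^N$ define
$$T(x)_{\sigma\sigma'}=\operatorname{tr}\big(D\,L_{\sigma_1\sigma_1'}\cdots L_{\sigma_N\sigma_N'}\big).$$
This is the twisted six-vertex transfer matrix with weights $(a,b,c\sqrt x)$. It preserves the number of minus signs, and we restrict it to states with $n$ minus signs.

The matrix $T(1)$ is nonnegative. It is irreducible, because exchanging two adjacent signs has positive weight. Let $\Lambda_{N,k}(h)$ be its Perron–Frobenius eigenvalue, and set
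$$f_{N,k}(h)=\log\frac{\Lambda_{N,k}(h)}{\Lambda_{N,0}(0)}.$$

**Proposition 3.** For even $k\ge2$ and $h\ge0$, every limit point of $f_{N,k}(h)$ as $N\to\infty$ lies between
$$\sup_{y\in\mathbb R}\,[khy-(k+2)\tau(y,1)]\qquad\text{and}\qquad\sup_{y\in\mathbb R}\,[khy-(k-1)\tau(y,1)].$$

**Proposition 4.** If $0\le v<\lambda$ and $h=g(\lambda-v)$, then $f_{N,k}(h)\to-k\,g(v)$ as $N\to\infty$.

*Proof of Theorem 2.* Let $t=(g(\lambda-v),g(v))$ with $0\le v<\lambda$. With suprema over $z=(y,1)$, the propositions give
$$\sup_z\,[k\langle t,z\rangle-(k+2)\tau(z)]\ \le\ 0\ \le\ \sup_z\,[k\langle t,z\rangle-(k-1)\tau(z)].$$
Letting $k\to\infty$ on the left gives $\langle t,z\rangle\le\tau(z)$. This extends to all $z$ by homogeneity, continuity and reflection, since $t_2\ge0$. So $t\in W$.

The case $v=0$ and symmetry give $\tau(z)\ge g(0)|z|_\infty$. Thus $\tau$ is a norm and $0$ is interior to $W$.

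If $t$ were interior to $W$, then $\frac k{k-2}t\in W$ for large $k$, and the right-hand supremum would be at most $-g(0)<0$. So $t\in\partial W$. The curve, with its endpoint at $v=\lambda$, meets every ray from $0$ in the first quadrant. Each such ray meets $\partial W$ exactly once. ∎

## 3. Proof of Proposition 3

Let $\mathbb P$ be the free FK measure on the image of $\mathbb L$ in the cylinder $(\mathbb R/N\mathbb Z)\times[0,M]$. We let $M\to\infty$ first. The symbols $\lesssim$ and $\asymp$ hide constants independent of $M$.

A *crossing* is a path from the bottom to the top. Its *displacement* is the horizontal displacement of its lift to the plane. The displacements of disjoint crossings differ by at most $2N$.

The complement of a crossing lifts to the plane, so (P1) and (P2) give the following.

> **(Cut)** Reveal the clusters of a set of vertices. If together they contain all vertices of some lattice crossing, then the remaining configuration, lifted to $\mathbb L$, is dominated by $\phi$.

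### Loops

Each unit square contains exactly one open diagonal, primal or dual. Join the midpoints of its sides in pairs by the two quarter circles that avoid this diagonal. This produces $\ell(\omega)$ loops, and $N$ arcs ending on the boundary.

By Euler's formula, the number of open edges plus twice the number of clusters equals the number of vertices plus $\ell(\omega)+O(N)$. Hence
$$\mathbb P[\omega]\asymp \sqrt q^{\,\ell(\omega)}/Z,\qquad Z=\sum_\omega\sqrt q^{\,\ell(\omega)}.$$
Call an arc from bottom to top a *strand*. If there are strands, let $X$ be the displacement of one of them, chosen by a fixed rule.

Orient all loops and arcs. Give weight $e^{\pm\lambda/4}$ to each left or right quarter turn, and $\mu^{\pm1}$ to each rightward or leftward passage through $\{0\}\times[0,M]$. Let $S_k(h)$ be the total weight of the oriented configurations with net upward flux $2k$. We compute it in two ways.

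First fix the arrows across the four sides of a square and sum over its two states. The result is $1$ if the arrows go straight through in both directions. It is $2\cosh(\lambda/2)$ if two opposite arrows point in and the other two point out. These are the weights $a=b$ and $c$ at $x=1$, divided by $1-s$. So $S_k(h)$ is the sum of the entries of $((1-s)^{-N}T(1))^M$, and
$$f_{N,k}(h)=\lim_{M\to\infty}\frac1M\log\frac{S_k(h)}{S_0(0)}.\tag2$$

Next fix $\omega$ and sum over orientations.

- A contractible loop contributes $e^\lambda+e^{-\lambda}=\sqrt q$.
- A non-contractible loop contributes $2<\sqrt q$ when $h=0$. There is no such loop if there is a strand or an open crossing.
- An upward or downward strand has weight $\asymp e^{\pm hX/2}$, and any other arc has weight $\asymp1$.

The flux is the number of upward strands minus the number of downward strands. Therefore, for $k\ge2$,
$$S_k(h)\asymp Z\,\mathbb E\big[e^{khX};\text{ at least }2k\text{ strands}\big],\qquad Z\,\mathbb P[\text{open crossing}]\lesssim S_0(0)\lesssim Z.\tag3$$

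### Upper bound

Each strand has an open crossing along one side. Suppose there are at least $2k$ strands and $X=j$. Then there are $k$ open crossings in distinct clusters, each with displacement $j+O(N)$. The number of choices for their starting points and displacements is bounded independently of $M$.

Fix a choice and reveal the $k$ clusters in turn. The first contains a crossing with probability at most $\mathbb P[\text{open crossing}]$. By (Cut) and (1), each later one is a new cluster with the required crossing with conditional probability $\lesssim e^{-\tau(j,M)}$. So (3) gives
$$S_k(h)\lesssim S_0(0)\sum_{|j|\le2NM}e^{khj-(k-1)\tau(j,M)}.$$
The upper bound follows from (2).

### Lower bound

We first note that the seminorm defined by $\phi^1$ in place of $\phi$ is zero. By (P1) and (P3), $\phi^1$ crosses an $(r+1)\times r$ lattice rectangle with probability at least $1/2$. So two vertices at distance at least $r$ are connected with probability at least $1/(2(r+1)^2)$. The seminorm therefore vanishes in some direction, and by quarter-turn symmetry it vanishes identically.

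Fix $y\in\mathbb Q$ and $\varepsilon>0$, and put $\beta=\tau(y,1)+\varepsilon$. Choose a large positive multiple $z\in(2\mathbb Z)^2$ of $(y,1)$, and then a large box $B$ centred at $0$, such that
$$\phi^0_B[0\leftrightarrow z]\ge e^{-\beta z_2},\qquad\phi^1[0\leftrightarrow z\text{ in }B]\ge e^{-\varepsilon z_2}.$$
For $0\le i\le2k+3$, let $U_i$ be the part of the tube $(iw,0)+\bigcup_{j\in\mathbb Z}(B+jz)$ between heights $0$ and $M$. Take $w$ to be a large odd integer, and then $N$ large, so that these tubes are disjoint on the cylinder.

Let $E_i$ be the event that $U_i$ contains an open crossing (for even $i$) or a dual-open crossing (for odd $i$). Chain the boxes using FKG, and use finite energy at the two ends. With (P2) and (P3), this gives
$$\mathbb P[E_i\mid\text{edges outside }U_i]\gtrsim e^{-\beta M}\ \text{ for all }i,\qquad \phi[E_i]\gtrsim e^{-\varepsilon M}\ \text{ for odd }i.\tag4$$

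Reveal the clusters of the vertices of $U_0$. Let $I$ be the event that they avoid $U_2,\dots,U_{2k+1}$. It contains $E_1\cap E_{2k+3}$, so $\mathbb P[I]\gtrsim e^{-2\beta M}$. By (Cut), FKG and (4),
$$\mathbb P[E_3\cap E_5\cap\dots\cap E_{2k+1}\mid I]\gtrsim e^{-k\varepsilon M}.$$
Now apply the first bound in (4) to $E_2,E_4,\dots,E_{2k}$ to get
$$\mathbb P[E_2\cap E_3\cap\dots\cap E_{2k+1}]\gtrsim e^{-((k+2)\beta+k\varepsilon)M}.$$

On this event, $k$ open and $k$ dual-open crossings alternate around the cylinder. Neighbouring ones are separated by a strand. So there are at least $2k$ strands, and $X=yM+O(N)$. By (2) and (3),
$$f_{N,k}(h)\ge khy-(k+2)\beta-k\varepsilon\qquad\text{for all large }N.$$
Let $\varepsilon\to0$ and take the supremum over $y$. ∎

## 4. Proof of Proposition 4

One checks that $a^2+b^2-c^2x=-\sqrt q\,ab$. By (YB), the matrices $T(x)$ commute for $s<x<1/s$, and hence for all $x$. So the Perron–Frobenius vector of $T(1)$ is an eigenvector of every $T(x)$. Its eigenvalue $\Lambda(x)$ is a real polynomial of degree at most $N$, continuous in $(\lambda,h)$, and $\Lambda(1)=\Lambda_{N,k}(h)$.

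### Step 1. Baxter's equation

**Lemma 5.** Let $\alpha=\mu s^n$. There is a real polynomial $Q$ of degree at most $n$, continuous in $(\lambda,h)$, with $Q(0)=1$ and
$$\Lambda(x)Q(x)=\alpha\,a^NQ(x/s^2)+\alpha^{-1}b^NQ(s^2x).\tag5$$

*Proof.* Let a prime denote evaluation at $x'=x/s^2$. We first show that
$$\Lambda(x)\Lambda(x')\equiv(ab')^N\pmod{b^N}.\tag6$$
The entries of $T(x)T(x')$ are traces of the same form as those of $T(x)$, taken on the space of $2\times2$ matrices $Y=(y_{ij})$. The twist becomes $Y\mapsto DYD$, and $L_{\epsilon\eta}$ becomes the map $K_{\epsilon\eta}Y=\sum_{\iota=\pm} L_{\epsilon\iota}Y(L'_{\iota\eta})^{\mathsf T}$. Explicitly,
$$
K_{++}Y=\begin{pmatrix}aa'y_{11}&ab'y_{12}\\c^2xy_{12}+ba'y_{21}&bb'y_{22}\end{pmatrix},\qquad
K_{+-}Y=c\begin{pmatrix}0&x'ay_{11}\\xb'y_{11}&xa'y_{12}+x'by_{21}\end{pmatrix},
$$
$$
K_{--}Y=\begin{pmatrix}bb'y_{11}&ba'y_{12}+c^2x'y_{21}\\ab'y_{21}&aa'y_{22}\end{pmatrix},\qquad
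K_{-+}Y=c\begin{pmatrix}by_{12}+a'y_{21}&b'y_{22}\\ay_{22}&0\end{pmatrix}.
$$
Let $\chi=\left(\begin{smallmatrix}0&1\\s&0\end{smallmatrix}\right)$. The identities $a'=-b/s$ and $c^2x=b^2+sab'$ give
$$K_{++}\chi=K_{--}\chi=ab'\chi,\qquad K_{+-}\chi=K_{-+}\chi=0,\qquad D\chi D=\chi .$$
At $x=s$ we have $b=a'=0$, $a=sb'$ and $c^2=ab'$, so all four maps take values in $\mathbb C\chi$. The maps they induce on the quotient by $\mathbb C\chi$ are therefore divisible by $b$. Splitting each trace between $\mathbb C\chi$ and the quotient proves (6).

Only the diagonal of $T(x)$ contributes to the coefficients of $x^0$ and $x^N$. These coefficients of $\Lambda$ are therefore
$$\alpha+\alpha^{-1}s^N\qquad\text{and}\qquad\alpha s^{N-2n}+\alpha^{-1}s^{2n}.\tag7$$

We now solve (5) as a power series $Q=\sum Q_jx^j$ with $Q_0=1$. By (7), the equation holds at order $0$. At order $j\ge1$ it reads
$$\alpha(s^{-2j}-1)(1-\mu^{-2}s^{2k+2j})\,Q_j=\sum_{i=1}^NO(s^{-2j})\,Q_{j-i}.$$
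So the $Q_j$ are determined, are continuous in $(\lambda,h)$, and grow at most exponentially. Thus $Q$ converges near $0$.

Solving (5) for $Q(x/s^2)$ continues $Q$ from any disc to one that is $s^{-2}$ times larger. The only possible obstruction is the zero of $a$ at $1/s$. So $Q$ is holomorphic on $|x|<s^{-3}$, and it is entire provided that
$$\Lambda(x')Q(x')-\alpha^{-1}b'^NQ(x)$$
vanishes to order $N$ at $x'=1/s$, that is, at $x=s$. Near $x=s$, equation (5) gives $\Lambda(x)Q(x)\equiv\alpha a^NQ(x')$ modulo $b^N$. Multiplying by $\Lambda(x')$, using (6) and dividing by $\alpha a^N$ gives the required vanishing.

The functions $\Lambda/a^N$ and $b/a$ are bounded at infinity. So (5) shows that $Q$ grows at most polynomially, and $Q$ is a polynomial of some degree $d$. Comparing leading coefficients with (7) gives $d=n$ or $\mu^2=s^{2d-N}$. Hence $d=n$ for all but countably many $\mu$, and by continuity $d\le n$ for all $\mu\ge1$. ∎

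### Step 2. An explicit function

For $|\operatorname{Re}v|<\lambda$, define the odd function
$$F(v)=v+\sum_{m\ne0}\frac{(-e^{v})^m}{m\cosh m\lambda}.$$
Poisson summation, with $\int_{\mathbb R}\frac{e^{tw}}{\cosh\lambda t}\,dt=\frac\pi\lambda\sec\frac{\pi w}{2\lambda}$, gives
$$\frac{dF}{dv}=\frac\pi\lambda\sum_{j\in2\mathbb Z+1}\sec\frac{\pi(v+i\pi j)}{2\lambda}.$$
Every term has positive real part. So $F$ is injective on the strip, and $\operatorname{Re}F$ increases strictly along horizontal lines. Moreover
$$\operatorname{Re}F(v)=2G(\lambda-v),$$
since both sides vanish on the imaginary axis and have the same horizontal derivative.

As $\rho\uparrow\lambda$, the value $\operatorname{Re}F(\rho+iy)$ therefore increases to
$$2G(-iy)=2\sum_{j\in2\mathbb Z+1}\log\coth\frac{\pi|y+\pi j|}{4\lambda}.$$
This limit is $2\pi$-periodic, even, and convex on $(-\pi,\pi)$. So it is at least $2G(0)=g(0)$.

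Denote the parameters in Proposition 4 by $\lambda_0,v_0,h_0$. Then $h_0=F(v_0)\in[0,g(0))$. By monotonicity and compactness, we can fix $\rho\in(0,\lambda_0)$ such that $\operatorname{Re}F>h_0$ on the line $\operatorname{Re}v=\rho$.

We now let $(\lambda,h)$ vary along the path
$$\Gamma=\{(\lambda,0):\lambda\ge\lambda_0\}\cup\{(\lambda_0,h):0\le h\le h_0\}.$$
On the first part of $\Gamma$, $\operatorname{Re}F>0$ on that line, and $F(v)\to v$ as $\lambda\to\infty$. By compactness, monotonicity and oddness, there is $\eta>0$ such that, everywhere on $\Gamma$,
$$\pm(\operatorname{Re}F(v)-h)\ge\eta\qquad\text{for }\rho\le\pm\operatorname{Re}v<\lambda.\tag8$$
From now on, constants in $O(\cdot)$ depend only on $k$, $\lambda_0$ and $\rho$.

### Step 3. A self-improving estimate

Let $A=\{e^{-\rho}<|x|<e^\rho\}$. Let $R$ be the ratio of the second term on the right of (5) to the first, so that
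$$\Lambda(x)Q(x)=\alpha a^NQ(x/s^2)\,(1+R)=\alpha^{-1}b^NQ(s^2x)\,(1+1/R).\tag9$$
Call a point of $\Gamma$ *good* if:

- $Q$ has $n$ zeros $x_1,\dots,x_n$ in $A$;
- $|R|<1/2$ on the inner boundary of $A$, and $|R|>2$ on the outer boundary.

At a good point,
$$R(x)=Cx^{N-n}\Big(\frac{1-s/x}{1-sx}\Big)^N\prod_j\frac{1-s^2x/x_j}{1-s^2x_j/x},\qquad C=\mu^{-2}\prod_jx_j\in\mathbb R.\tag{10}$$
This has no zeros or poles in $\Omega$. Expanding the logarithms gives $R(-e^v)=\pm e^{\Phi(v)}$ for $|\operatorname{Re}v|<\lambda$, where
$$\Phi(v)=\log|C|+r_0v+\sum_{m\ne0}\frac{r_m}m(-e^v)^m,\qquad r_m=Ns^{|m|}-s^{2|m|}\sum_jx_j^{-m}.\tag{11}$$

**Lemma 6.** At a good point, $\Lambda$ has exactly $2k$ zeros in $A$, and
$$\Phi(v)=\tfrac N2\big(F(v)-h\big)+kv+O(1)\qquad\text{for }|\operatorname{Re}v|<\lambda.\tag{12}$$

*Proof.* By (9), the zeros of $1+R$ in $A$ are the $x_j$ together with the zeros $z_l$ of $\Lambda$ in $A$.

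Integrate $\frac1{2\pi i}x^{-m}\,d\log(1+R)$ over $\partial A$. On the outer circle write $1+R=R(1+1/R)$; the factor $R$ contributes $r_m$. The logarithms of $1+1/R$ on the outer circle and of $1+R$ on the inner circle are single-valued and bounded by $1$. Integrating these two terms by parts gives
$$\sum_jx_j^{-m}+\sum_lz_l^{-m}=r_m+O(|m|e^{|m|\rho}).$$

For $m=0$ there is no error, so the number of $z_l$ is $r_0-n=N-2n=2k$. For $m\neq0$ the sum over $l$ can then be absorbed into the error. Substituting into the definition of $r_m$ gives
$$r_m=\frac N{2\cosh m\lambda}+O\big(|m|e^{-|m|(2\lambda-\rho)}\big).$$
These errors contribute $O(\sum_{m\ge1} e^{-m(\lambda-\rho)})=O(1)$ to (11).

It remains to find $C$. The mean of $\log|1+R|$ is $O(1)$ on the inner circle, where $1+R$ has winding number $0$. It is $\log|C|+r_0\rho+O(1)$ on the outer circle. Jensen's formula therefore gives
$$\log|C|=-\sum_j\log|x_j|+O(1).$$
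By (10), also $\log|C|=-hN+\sum_j\log|x_j|$. Adding the two gives $\log|C|=-hN/2+O(1)$. Since $r_0=N/2+k$, (12) follows. ∎

By (8) and (12), at every good point,
$$|R(x)|^{\mp1}=O(e^{-\eta N/2})\qquad\text{for }\rho\le\pm\log|x|\le\lambda.\tag{13}$$
This is much stronger than the bound assumed in the definition of a good point.

### Step 4. A starting point

**Lemma 7.** For each large $N$ there is a good point $(\lambda_N,0)$ such that the zeros of $\Lambda$ in $A$ tend to $-1$ as $N\to\infty$.

*Proof.* Fix $N$, take $h=0$ and let $s\to0$. A trace defining $T(x)$ contains at most $n$ pairs $L_{+-},L_{-+}$, and $sc^2\to1$. So $s^nT(x)\to x^nT_*(x)$, where $T_*$ has degree at most $2k$. Along a subsequence, $s^n\Lambda\to x^nH$, where $\deg H\le2k$ and $H(1)$ is the spectral radius of $T_*(1)$.

Consider a state whose signs alternate except at $2k$ well-separated pairs $++$. Keep one sign of each pair and reverse all the other signs. The corresponding entry of $T_*(1)$ is $1$, and each pair has moved one step left or right, as we choose. Confining the pairs to disjoint intervals of length of order $N$ and counting walks gives
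$$H(1)\ge(2-o(1))^{2k}\qquad\text{as }N\to\infty.\tag{14}$$

With $N$ fixed, pass to a further subsequence along which a multiple of $Q$ converges to a nonzero polynomial $Q_*=u_0+\dots+u_nx^n$. Multiplying (5) by $s^n$ and taking the limit gives
$$H(x)Q_*(x)=u_n+u_0x^{n+2k}.$$
Thus $u_n=H_0u_0$ and $u_0=H_{2k}u_n$, where the $H_j$ are the coefficients of $H$. Since $HQ_*\neq0$, both $u_0$ and $u_n$ are nonzero.

All zeros of $H$ and $Q_*$ therefore have the same modulus $r$, and $r^{n+2k}=|u_n/u_0|=r^{-n}$. Hence $r=1$ and $|H_{2k}|=1$. By (10), $|R|\to|x|^{N-n}$ on $\overline A$. So the point is good for small $s$ in the subsequence, and the zeros of $\Lambda$ in $A$ converge to those of $H$.

Finally, $H(1)$ is the product of the distances from $1$ to these $2k$ points of the unit circle. By (14), they all tend to $-1$ as $N\to\infty$. ∎

### Step 5. Following the zeros

For large $N$, every point of $\Gamma$ is good. Indeed, the good set is nonempty by Lemma 7, and it is open by Lemma 5. It is also closed. At a limit of good points, $Q$ has $n$ zeros in $\overline A$ and (13) still holds. These zeros satisfy $R=-1$ by (9), so none lies on $\partial A$.

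The $2k$ zeros of $\Lambda$ in $A$ thus move continuously along $\Gamma$ without meeting $\partial A$. Write them as $-e^{v_l}$, with $v_l$ continuous along $\Gamma$ and $v_l=o(1)$ at $(\lambda_N,0)$.

Since $R=-1$ at these zeros, $\Phi(v_l)\in i\pi\mathbb Z$. By continuity, $\Phi(v_l)$ is constant along $\Gamma$. By (12) at $(\lambda_N,0)$, this constant is $o(N)$. So (12) at $(\lambda_0,h_0)$ gives
$$F(v_l)-h_0+2kv_l/N\longrightarrow0 .$$
The function $F(v)-v$ is bounded for $|\operatorname{Re}v|\le\rho$, so $v_l$ stays bounded. Hence $F(v_l)\to h_0=F(v_0)$, and injectivity gives
$$v_l\longrightarrow v_0\qquad(l=1,\dots,2k).\tag{15}$$

### Step 6. The eigenvalue

We work at $(\lambda_0,h_0)$. By (9) and (13), $\Lambda$ has no other zeros in $\overline\Omega$. For $|x|=s$, use the first expression in (9) at $x$ and the second at $x/s^2$. The factors $\alpha$ and $Q$ cancel in the product, leaving
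$$\Lambda(x)\Lambda(x/s^2)=\big(a(x)\,b(x/s^2)\big)^N\big(1+O(e^{-\eta N/2})\big).$$

Let $\nu$ be harmonic measure on $\partial\Omega$ seen from $1$. It is invariant under $x\mapsto1/\bar x$, which equals $x/s^2$ on the inner circle. Hence
$$\int\log|\Lambda|\,d\nu=N\kappa+o(1),\qquad \kappa=\int_{|x|=s}\log|a(x)b(x/s^2)|\,d\nu,$$
and $\kappa$ depends only on $\lambda_0$. The Poisson–Jensen formula and (15) now give
$$\log\Lambda_{N,k}(h_0)=\int\log|\Lambda|\,d\nu-\sum_{l=1}^{2k}G(v_l)=N\kappa-k\,g(v_0)+o(1).$$
The same argument with $k=0$ and $h_0=0$ gives $\log\Lambda_{N,0}(0)=N\kappa+o(1)$. Subtracting proves Proposition 4, and with it Theorems 1 and 2. ∎

## References

- [B] R. J. Baxter, *Exactly Solved Models in Statistical Mechanics*, Academic Press, 1982.
- [BKW] R. J. Baxter, S. B. Kelland, F. Y. Wu, Equivalence of the Potts model or Whitney polynomial with an ice-type model, *J. Phys. A* 9 (1976).
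- [DGHMT] H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu, V. Tassion, Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$, arXiv:1611.09877.
- [DKKMO] H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu, M. Oulamara, Rotational invariance in critical planar lattice models, arXiv:2012.11672.
- [DLM] H. Duminil-Copin, J.-H. Li, I. Manolescu, Universality for the random-cluster model on isoradial graphs, *Electron. J. Probab.* 23 (2018).
- [DV] C. Destri, H. J. de Vega, New thermodynamic Bethe ansatz equations without strings, *Phys. Rev. Lett.* 69 (1992).
- [F] M. Fujimoto, Equilibrium crystal shape of the Potts model at the first-order transition point, *J. Phys. A* 30 (1997), 3779.
- [G] G. Grimmett, *The Random-Cluster Model*, Springer, 2006.
- [KBP] A. Klümper, M. T. Batchelor, P. A. Pearce, Central charges of the 6- and 19-vertex models with twisted boundary conditions, *J. Phys. A* 24 (1991).
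- [KRS] P. P. Kulish, N. Yu. Reshetikhin, E. K. Sklyanin, Yang–Baxter equation and representation theory I, *Lett. Math. Phys.* 5 (1981).
- [MM] I. Manolescu, M. Mohanarangan, The Wulff crystal of self-dual FK-percolation becomes round when approaching criticality, arXiv:2603.16318.
- [RS] N. Reshetikhin, A. Sridhar, Integrability of limit shapes of the six vertex model, arXiv:1510.01053.
- [Ru] S. B. Rutkevich, Comment on "Equilibrium crystal shape of the Potts model at the first-order transition point", arXiv:cond-mat/0204069.
- [S] Yu. G. Stroganov, A new calculation method for partition functions in some lattice models, *Phys. Lett. A* 74 (1979).
- [YY] C. N. Yang, C. P. Yang, One-dimensional chain of anisotropic spin-spin interactions I, *Phys. Rev.* 150 (1966).
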